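\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S^{n-1}}
\newcommand{\e}{\varepsilon}
\newcommand{\D}{\mathcal D}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\diam}{diam}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\title[Convexity of singularities in fractional curvature flow]{Convexity of singularities in the fractional mean curvature flow of small order}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{53E10, 35R11, 35D40.}
\keywords{Nonlocal curvature flows, mean convexity, convexity estimates, noncollapsing, level set flow.}

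\begin{document}

\begin{abstract}
We study the singularities of the fractional mean curvature flow of order $s$ of a mean convex set. For small $s$, and under a scale invariant lower bound on the initial curvature, we prove that the evolving sets are almost convex at small scales, with an algebraic rate and up to extinction. Hence every blow-up limit is convex, at the first singular time and at all later ones, and the flow is noncollapsed. The result holds in all dimensions, and applies to every compact set of class $C^{1,1}$, of any topology, once $s$ is small enough.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $n\ge2$ and $s\in(0,1)$. The fractional mean curvature flow moves the boundary of a set $E_t\subset\R^n$, with outer normal $\nu$, by the law
\begin{equation}\label{flow}
\partial_tx\cdot\nu=-H^s_{E_t}(x),\qquad
H^s_F(x):=\mathrm{PV}\!\int_{\R^n}\frac{\chi_{\R^n\setminus F}(y)-\chi_F(y)}{|x-y|^{n+s}}\,dy .
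\end{equation}
Smooth solutions exist for a short time \cite{JL}, and the level set method continues them past singularities \cite{I,CMP}. The flow preserves convexity \cite{CNR} and, while it is smooth, the positivity of $H^s$ \cite{SV}. Cesaroni and Novaga \cite{CN} developed the weak theory of mean convex sets: they proved that the level set flow is monotone and that it preserves outward minimality. Singularities can form before extinction, even in the plane \cite{CSV}.

In the local case, the main fact about the singularities of a mean convex flow is that they are convex. This is due to Huisken and Sinestrari \cite{HS} and to White \cite{W}, see also \cite{HK}. The proofs use the maximum principle for the second fundamental form, together with integral estimates, Huisken's monotonicity formula or Andrews' noncollapsing estimate \cite{A}. These arguments have no known counterpart for \eqref{flow}, and the results on blow-up limits that we know of concern convex sets or special solutions. There are self-shrinkers bounded by several concentric spheres \cite{CN1}. The shrinking sphere is unstable when $s$ is small, and for some $s$ there are convex self-shrinkers which are not round \cite{CN2}. So spheres and cylinders are not the only models, and the natural question is whether convexity survives.

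In this paper we show that it does, for small $s$. Let $E$ be a compact set of class $C^{1,1}$, with exterior tangent balls of radius $r$, such that $sH^s_E\ge a\,r^{-s}$ on $\partial E$. Our main result, Theorem \ref{main}, states that if $s\le s_0(n,a)$ then, for all $t\ge0$,
\begin{equation}\label{est}
x,y\in E_{t+\tau},\quad \tau=\frac{4s}{a}\,r^{s-\beta}|x-y|^{1+\beta}
\qquad\Longrightarrow\qquad [x,y]\subseteq E_t ,
\end{equation}
where $\beta>s$ is an absolute constant. Time scales like length to the power $1+s$, so the delay $\tau$ disappears under blow-up and \emph{every limit flow is convex}. Theorem \ref{noncoll} adds a noncollapsing estimate at the natural scale $(H^s)^{-1/s}$. For $s\le s_0(n)$ the assumption on the curvature is automatic whenever $\diam E\le(4/3)^{1/s}r$, see Corollary \ref{all}.

The result is not the full analogue of the local theorem. The threshold $s_0$ is very small, and we do not treat larger orders, nor mean convex sets whose curvature is much smaller than $r^{-s}/s$.

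The proof is a maximum principle for the arrival time $u$, applied to the defect $\min\{u(x),u(y)\}-u(z)$, where $z$ is close to $[x,y]$. It is in the spirit of the concavity principle of Korevaar \cite{K} and of the semiconcavity estimates of Ishii and Lions \cite{IL}. As $s\to0$ the rescaled flow tends to motion with constant speed \cite{CDNP}, and this handles the triples of size bounded below. It gives no information on smaller triples, which are the ones that matter at a singularity. There we have to compare the curvatures at $x$, $y$ and $z$. For a convex set this can be done by integrating along rays, an idea which goes back to the Brunn--Minkowski theory. For a set with relative defect of convexity $\delta$, the rays that graze the boundary give an error of order $\delta$, which is too large. The main new step is to replace rays by slightly bent curves, which cross the boundary transversally. The error then becomes superlinear in $\delta$.

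\smallskip

Section \ref{def} introduces the class of initial sets and the limit flows. Section \ref{level} collects the properties of the arrival time. Section \ref{three} sets up the maximum principle, and Section \ref{contact} contains the comparison of curvatures. The main results are stated and proved in Section \ref{final}.

\section{Main definitions and properties}\label{def}

We denote by $B(x,\rho)$ the open ball, and we let $B_\rho=B(0,\rho)$. If the kernel in \eqref{flow} is replaced by an even kernel $K\ge0$, we write $H^K_F$ for the resulting curvature. When $K$ is integrable, it is defined for every measurable $F$ and every $x$ by
\begin{equation}\label{int}
H^K_F(x)=\|K\|_{L^1}-2\int_{F-x}K .
\end{equation}

\begin{definition}[Pinched sets]
Let $E$ be the closure of a bounded open set with boundary of class $C^{1,1}$, and let $a,r>0$. We say that $E$ is {\bf $(a,r)$-pinched} if every $x\in\partial E$ lies on the boundary of an open ball of radius $r$ disjoint from $E$, and $sH^s_E(x)\ge a\,r^{-s}$.
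\end{definition}

\begin{remark}[Arbitrary sets and small $s$]\label{every}
Let $E$ have exterior tangent balls of radius $r$ and diameter $D\ge r$, and let $s\le1/2$. Splitting the integral in \eqref{flow} at the distances $r$ and $D$ from $x$, we get
\[
s\,r^sH^s_E(x)\ge|\Sp|\big(2(r/D)^s-1\big)-C(n)s .
\]
So $E$ is $(|\Sp|/4,r)$-pinched if $(D/r)^s\le4/3$ and $s$ is small in terms of $n$.
\end{remark}

\begin{remark}[Thin sets]
Fix $s$ and $a$. A thin tubular neighborhood of a closed smooth submanifold has exterior tangent balls of a fixed radius $r$, and its curvature tends to $+\infty$ as the thickness tends to $0$. So it is eventually $(a,r)$-pinched.
\end{remark}

\begin{definition}[Limit flows]
Let $x_j\in E_{t_j}$ with $\inf_jt_j>0$, and let $\rho_j\to0$. A {\bf limit flow} is a Kuratowski limit in $\R^n\times\R$ of the sets
\[
\big\{(\xi,\tau)\text{ s.t. }x_j+\rho_j\xi\in E_{t_j+\rho_j^{1+s}\tau}\big\}.
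\]
Such limits always exist along subsequences. Tangent flows correspond to the case in which $(x_j,t_j)$ is fixed.
\end{definition}

We will use the following elementary fact. If $S\subseteq\overline B_\rho$ is convex, its perimeter is at most $C(n)\rho^{n-1}$, and therefore
\begin{equation}\label{layer}
\big|\{\zeta\in S\text{ s.t. }\dist(\zeta,\R^n\setminus S)<h\}\big|\le C(n)\,h\,\rho^{n-1}\qquad\text{for all }h>0 .
\end{equation}
In particular $S$ contains a ball of radius $c(n)|S|\rho^{1-n}$.

\section{Level set formulation and arrival time}\label{level}

From now on $E$ is $(a,1)$-pinched, which is not restrictive by scaling. We fix
\[
\beta:=10^{-4},\qquad\gamma:=10^{-3},\qquad s\le\beta^2/100,\qquad\beta':=\beta-2s .
\]
Constants $C,c>0$ depend only on $n$ and $a$. For $\ell\ge0$ we consider the kernel
\[
K(\zeta):=\frac{k(|\zeta|)}{|\zeta|^{n-1}},\qquad
k(\rho):=\frac{2s}{a}\,\rho^{-1-s}\Big(\frac{\rho}{\rho+\ell}\Big)^{\gamma+s},\qquad\mu(\rho):=\rho\,k(\rho).
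\]
For $\ell=0$ the $K$-curvature flow is \eqref{flow}, with unit of time $2s/a$. For $\ell>0$ the kernel is integrable. In all cases
\begin{equation}\label{mu}
-s\le\frac{\rho\mu'(\rho)}{\mu(\rho)}\le\gamma,\qquad\mu(\rho)\le Cs\rho^{-s},\qquad|D^jK(\zeta)|\le\frac{CK(\zeta)}{|\zeta|^j}\quad(j=1,2).
\end{equation}
Since $H^K_E\ge2$ for $\ell=0$, we may and will take $\ell$ so small that $H^K_E\ge3/2$ on $\partial E$.

Let $v$ be the viscosity solution of the level set equation for the $K$-curvature flow \cite{I,CMP}, starting from the signed distance to $\partial E$, positive inside $E$. The outer and inner flows are $E^+(t)=\{v(\cdot,t)\ge0\}$ and $E^-(t)=\{v(\cdot,t)>0\}$. By the flow of $E$ we mean the outer one. According to \cite[Remark 2.4 and Proposition 4.1]{CN}, for $t\ge0$ and small $h>0$ there holds $E^+(t+h)\subseteq E^-(t)$, and the boundaries of these sets are at distance at least $h$. Hence the arrival time $u(x):=\sup\{t\text{ s.t. }x\in E^+(t)\}$ is $1$-Lipschitz in $E$ and vanishes on $\partial E$. We extend it by $u:=-\min\{\dist(\cdot,E),1/2\}$ outside $E$. Then $u$ is $1$-Lipschitz in $\R^n$, and
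\[
E^+(t)=\{u\ge t\},\qquad E^-(t)=\{u>t\}\qquad\text{for }t\ge0 .
\]

\begin{proposition}\label{arrival}\
\begin{enumerate}
\item If $t>-1/2$, $\rho\le1$ and $u\ge t$ in $B(x,\rho)$, then
\begin{equation}\label{ball}
u(x)\ge t+c\rho^{1+s}.
\end{equation}
\item Let $\ell>0$ and $u(x)=t>0$. If $0<V<H^K_{\{u\ge t\}}(x)$, then $u\ge t-h$ in $\overline B(x,Vh)$ for small $h>0$. If $V>\max\{H^K_{\{u>t\}}(x),0\}$, then $\min_{\overline B(x,Vh)}u\le t-h$ for small $h>0$.
\item As $\ell\to0$, the arrival times converge pointwise to the one with $\ell=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) A ball of radius $\rho$ has $K$-curvature at most $C\rho^{-s}$, so for $t\ge0$ the claim follows by comparison with shrinking balls. If $t<0$, the exterior ball condition implies that the signed distance of $x$ is at least $t+\rho$. Then either $t\le-\rho/2$ and $u(x)\ge t+\rho/2$, or $B(x,\rho/2)\subseteq E$ and the previous case applies.

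(2) By the semigroup property, $\max\{u-t,0\}$ is the level set solution starting from $\max\{u,0\}$. As $K$ is integrable, the viscosity inequalities at a point $\xi$ with $u(\xi)>0$ read as follows, see \cite{I,S}. If a smooth function $\phi$ with $\nabla\phi(\xi)\ne0$ touches $u$ at $\xi$, then
\[
|\nabla\phi(\xi)|\,H^K_{\{u\ge u(\xi)\}}(\xi)\le1\ \text{ (from above)},\qquad
|\nabla\phi(\xi)|\,H^K_{\{u>u(\xi)\}}(\xi)\ge1\ \text{ (from below)}.
\]
By \eqref{ball}, no smooth function touches $u$ from below with zero gradient. By \eqref{int} and monotone convergence, the first curvature is lower semicontinuous in $\xi$ and the second is upper semicontinuous. So, near $x$, $u$ is a viscosity subsolution of $|\nabla u|\le1/V$ in the first case, and a supersolution of $|\nabla u|\ge1/V$ in the second. Both claims follow by comparison with cones.

(3) The curvatures converge along sequences of sets converging in $C^2$, and they are bounded on balls uniformly in $\ell$. By the stability theorem \cite[Theorem 3.2]{CDNP}, the level set solutions converge locally uniformly. For $\ell=0$ and $x\in E$, we have $v(x,t)>0$ if $t<u(x)$ and $v(x,t)<0$ if $t>u(x)$. This gives the claim.
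\end{proof}

\section{A three point maximum principle}\label{three}

Let $\e(d):=d^{1+\beta}$. We call a triple $(x,y,z)$ \emph{admissible} if $\dist(z,[x,y])\le\e(|x-y|)$. For $T\ge0$ we define
\[
\Phi_T(x,y,z):=\min\{u(x),u(y),T\}-u(z)-2\e(|x-y|),\qquad M(T):=\sup\Phi_T\ge0,
\]
where the supremum is taken over admissible triples. Our aim is to show that $M\equiv0$. Since $u$ is $1$-Lipschitz, for \emph{all} triples there holds
\begin{equation}\label{alltriples}
u(z)\ge\min\{u(x),u(y),T\}-2\e(|x-y|)-M(T)-\big(\dist(z,[x,y])-\e(|x-y|)\big)_+ .
\end{equation}
We first record what the condition $M(T)=0$ says about a single time slice.

\begin{proposition}\label{almost}
There are $\rho_1,C_1,C_2>0$ such that the following holds whenever $M(T)=0$, $-1/4\le t\le T$ and $\rho\le\rho_1$.
\begin{enumerate}
\item If $S\subseteq\{u\ge t\}$ and $\diam S\le2\rho$, then $u\ge t-C\rho^{1+\beta}$ in $\conv S$. Moreover $u>t$ at the center of every ball of radius $C_1\rho^{1+\beta'}$ contained in $\conv S$.
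\item If $u(x)=t$, there is a unit vector $e$ such that $(\xi-x)\cdot e\le C_1\rho^{1+\beta'}$ for all $\xi\in\{u\ge t\}\cap\overline B(x,\rho)$.
\item If $u(x)\ge t$ and $B(o,w)\subseteq\{u\ge t\}\cap B(x,\rho)$ with $w\ge C_2\rho^{1+\beta'}$, then $u\ge t$ in $B(x+\sigma(o-x),\sigma w/2)$ for all $\sigma\in(0,1]$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) By Carath\'eodory's theorem, a point of $\conv S$ is reached from $S$ by $n$ successive convex combinations of two points. Each of them lowers the bound on $u$ by at most $2\e(2\rho)$. The second claim follows from \eqref{ball}, since $(1+\beta')(1+s)\le1+\beta$.

(2) By (1), the convex hull of $\{u\ge t\}\cap\overline B(x,\rho)$ does not contain $B(x,C_1\rho^{1+\beta'})$.

(3) Let $w_0:=w$ and $w_{j+1}:=w_j-2C_12^{-j\beta'}\rho^{1+\beta'}$, so that $w_j\ge w/2$ if $C_2$ is large. Assume that $u\ge t$ in $B(x+2^{-j}(o-x),2^{-j}w_j)$. We apply (1), with $2^{-j}\rho$ in place of $\rho$, to the union of this ball and $\{x\}$. We get $u\ge t$ in $B(x+\sigma(o-x),\sigma w_{j+1})$ for $\sigma\in[2^{-j-1},2^{-j}]$, and we conclude by induction.
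\end{proof}

We now use the evolution equation at a maximum point.

\begin{proposition}\label{maxpoint}
Let $\ell>0$ and let $(x,y,z)$ be admissible, with $x\ne y$ and $\Phi_T(x,y,z)=M(T)$. Set
\begin{gather*}
d:=|x-y|,\qquad\delta:=d^\beta,\qquad\e:=\e(d)=d\delta,\\
t:=u(z),\qquad t':=\min\{u(x),u(y),T\},\qquad A:=\{u\ge t'\},\qquad U:=\{u>t\}.
\end{gather*}
Then $\delta\le1/2$, $t>0$ and $u(x)=u(y)=t'$. There are $\lambda\in(0,1)$ and a unit vector $\nu\perp x-y$ such that, with $p:=(1-\lambda)x+\lambda y$, we have $z=p+\e\nu$ and $B(p,\e)\subseteq U$. Moreover
\begin{equation}\label{speed}
H^K_U(z)\ge(1-\lambda)H^K_A(x)+\lambda H^K_A(y)+\delta^2/3 .
\end{equation}
\end{proposition}

\begin{proof}
We have $2\e\le t'-t\le d/2+\e$, so $\delta\le1/2$. Suppose that $t\le0$. By the exterior ball condition there is $q$ such that $B(q,1)\cap E=\emptyset$ and $u\le\max\{|\cdot-q|,1/2\}-1$, with equality at $z$. Let $\varrho:=\max\{|z-q|,1/2\}$. The segment $[x,y]$ meets $\overline B(q,\varrho+\e)$, so
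\[
\min\{|x-q|,|y-q|\}\le\sqrt{(\varrho+\e)^2+d^2/4}\le\varrho+\e+d^2/4 .
\]
This gives $t'-t\le\e+d^2/4<2\e$, a contradiction. Hence $t>0$.

By maximality $u\ge t$ in the open $\e$-neighborhood of $[x,y]$, which is then contained in $U$ by \eqref{ball}. So $\dist(z,[x,y])=\e$. The projection $p$ of $z$ on $[x,y]$ is not an endpoint, because $t'-t\ge2\e$. This defines $\lambda$ and $\nu$.

Let $V_x>0$ be such that $u\ge t'-h$ in $\overline B(x,V_xh)$ for small $h$. We can always take $V_x=1$. We can take any $V_x<H^K_A(x)$ if $u(x)=t'$, by Proposition \ref{arrival}, and any $V_x$ at all if $u(x)>t'$. Choose $V_y$ in the same way, and let $\bar V:=(1-\lambda)V_x+\lambda V_y$. With $e:=(y-x)/d$ and $\tan\alpha=\delta$, set
\[
x':=x+hV_x(\nu\cos\alpha+e\sin\alpha),\qquad y':=y+hV_y(\nu\cos\alpha-e\sin\alpha).
\]
Up to errors $O(h^2)$ we have
\[
\dist(z,[x',y'])=\e-h\bar V\cos\alpha,\qquad\e(|x'-y'|)=\e-hg,
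\]
where $g:=(1+\beta)\delta(V_x+V_y)\sin\alpha\ge\delta\bar V\sin\alpha$. Since $M(T)=t'-t-2\e$, inequality \eqref{alltriples} for the pair $x',y'$ gives
\[
u\ge t-h-O(h^2)\qquad\text{in }\overline B\big(z,h(\bar V\cos\alpha+g)\big).
\]
By Proposition \ref{arrival}(2) this forces $H^K_U(z)\ge\bar V\cos\alpha+g\ge\bar V\sqrt{1+\delta^2}$. The left-hand side is finite, so $u(x)=u(y)=t'$. Letting $V_x\to\max\{H^K_A(x),1\}$ and $V_y\to\max\{H^K_A(y),1\}$ we obtain \eqref{speed}.
\end{proof}

\section{Comparison of curvatures at a contact point}\label{contact}

In this section we show that \eqref{speed} cannot hold at a first contact.

\begin{proposition}\label{nocontact}
There is $s_0=s_0(n,a)>0$ with the following property. If $s\le s_0$, $\ell>0$ and $M(T)=0$, then $\Phi_T(x,y,z)<0$ for every admissible triple with $x\ne y$.
\end{proposition}

\begin{proof}
We assume that $\Phi_T(x,y,z)=0$ and use the notation of Proposition \ref{maxpoint}. Note that $t'=t+2\e\le T$. A small constant $d_1=d_1(n,a)$ is fixed in Steps 2--7, independently of $s$ and $\ell$. The constant $s_0$ is chosen afterwards, in Step 1.

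\smallskip
\noindent{\bf Step 1: very small scales, and the case $d\ge d_1$.}

Let $r_0:=\min\{d,d_1\}^4$, and write $K=K_0+K_1$ with $K_1(\zeta):=K(\zeta)\min\{1,(|\zeta|/r_0)^\gamma\}$. For $\rho\le r_0$, the fraction of $\partial B(z,\rho)$ occupied by $U$ is at least $1/2-C\rho/\e$, since $B(p,\e)\subseteq U$. By Proposition \ref{almost}(2), the fractions of $\partial B(x,\rho)$ and $\partial B(y,\rho)$ occupied by $A$ are at most $1/2+C\rho^{\beta'}$. By \eqref{mu} we get
\[
H^{K_0}_U(z)-(1-\lamb)H^{K_0}_A(x)-\lambda H^{K_0}_A(y)\le C\int_0^{r_0}\Big(\frac\rho\e+\rho^{\beta'}\Big)k(\rho)\,d\rho\le C\Big(\frac{r_0}\e+r_0^{\beta'}\Big)\mu(r_0).
\]
Therefore \eqref{speed} and \eqref{int} give
\begin{equation}\label{upper}
2J+\frac{\delta^2}3\le C\Big(\frac{r_0}\e+r_0^{\beta'}\Big)\mu(r_0),\qquad
J:=\int_{U-z}K_1-(1-\lambda)\int_{A-x}K_1-\lambda\int_{A-y}K_1 .
\end{equation}
Suppose that $d\ge d_1$. Since $A\subseteq U$ and $|z-x|,|z-y|\le2$, we have
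\[
J\ge-\sup_{|h|\le2}\|K_1(\cdot+h)-K_1\|_{L^1}\ge-C(d_1)s
\]
by \eqref{mu}. Then \eqref{upper} gives $d_1^{2\beta}\le C(d_1)s$, which is false if $s_0$ is small.

\smallskip
\noindent{\bf Step 2: setting for $d<d_1$, and large scales.}

From now on $d<d_1$. Since $s\le\beta^2/100$, taking $d_1$ small we can bound any factor $C|\log d|^2d^{-10s}$ by $\delta^{-\beta}$, and we will do so without comment. We set
\[
\mu_0:=\mu(d),\qquad r_1:=d^5,\qquad w:=d\delta^{0.05},\qquad R:=d\delta^{-0.05}.
\]
Let $L$ be the smallest number such that $L\ge10R$ and
\begin{equation}\label{defL}
(d/\rho)^2\,\rho^{-n}|A\cap B(p,\rho)|\le\delta^{1.1}\qquad\text{for all }\rho\ge L .
\end{equation}
Then $L\le Cd\delta^{-0.55}$. For $\rho\le d\delta^{-0.6}$ we have $C\rho^{\beta'}\le\delta^{0.999}$, and by \eqref{mu}
\begin{equation}\label{sizes}
\mu\le\delta^{-\gamma}\mu_0\ \text{ in }[d^6,d\delta^{-0.6}],\qquad
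\mu\ge\delta^\gamma\mu_0\ \text{ in }[w,R],\qquad
\int_{B_{4r_1}}K_1\le\delta^2\mu_0 .
\end{equation}
In particular \eqref{upper} yields
\begin{equation}\label{goal}
J\le\delta^2\mu_0 .
\end{equation}
We will contradict this inequality. Consider the closed set
\[
G:=\{\zeta\text{ s.t. }u\ge t\text{ in }B(p+\zeta,\e)\}.
\]
It contains $0$. By \eqref{ball} and the Lipschitz bound we have
\begin{equation}\label{incl}
G+B(-\e\nu,\e)\subseteq U-z,\qquad(A-p)+\overline B_\e\subseteq G .
\end{equation}
The first inclusion shows that $G-h\nu\subseteq U-z$ for small $h>0$, so $G\subseteq U-z$ up to a negligible set. Hence
\begin{equation}\label{split}
J=\int_{(U-z)\setminus G}K_1+\D(K_1),\qquad
\D(f):=\int_Gf-(1-\lambda)\int_{A-x}f-\lambda\int_{A-y}f .
\end{equation}
Moreover, if $\zeta_x\in A-x$, $\zeta_y\in A-y$ and $|\zeta_x-\zeta_y|\le8L$, then \eqref{alltriples} for the pair $x+\zeta_x$, $y+\zeta_y$ gives
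\begin{equation}\label{pair}
u\ge t-\delta^{1-\beta}|\zeta_x-\zeta_y|\qquad\text{in }B\big(p+(1-\lambda)\zeta_x+\lambda\zeta_y,\e\big).
\end{equation}
Indeed, if this pair is shorter than $d$ the bound holds even with $t$ on the right. Otherwise we use that $2\e(d+\Delta)-2\e(d)\le\delta^{1-\beta}\Delta$ for $0\le\Delta\le8L$.

Let $\chi$ be a smooth nonincreasing function, equal to $1$ in $[0,1]$ and to $0$ in $[2,\infty)$. We write $K_1=K_2+K_3$, where $K_2(\zeta):=K_1(\zeta)\chi(|\zeta|/L)$. Using $A-p\subseteq G$, Taylor's formula on $[x,y]$ and \eqref{mu}, we get with $R_j:=2^jL$
\begin{equation}\label{far}
\D(K_3)\ge-C\sum_{j\ge0}\Big(\frac d{R_j}\Big)^2\frac{|A\cap B(p,R_j)|}{R_j^n}\,\mu(R_j)\ge-\delta^{1.09}\mu_0 .
\end{equation}
Here the terms with $R_j\le d\delta^{-0.6}$ are bounded by \eqref{defL} and \eqref{sizes}, and the others by $C(d/R_j)^{2-\gamma}\mu_0$.

\smallskip
\noindent{\bf Step 3: a gain when $A$ is thin.}

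We claim that, for $\rho\in\{w,R\}$,
\begin{equation}\label{alt}
\text{either}\quad\int_{(U-z)\setminus G}K_1\ge c\,\e\,k(\rho),\qquad\text{or}\quad A\cap B(p,\rho)\text{ contains a ball of radius }c\rho .
\end{equation}
Let $\theta\in\Sp$ satisfy $\theta\cdot\nu\le-1/2$, and let $G_\theta:=\{r\ge0\text{ s.t. }r\theta\in G\}$. By \eqref{incl}, $r\theta\in U-z$ for all $r\in G_\theta+(0,\e)$. Each component of $[0,\rho]\setminus G_\theta$ has its left endpoint in $G_\theta$. So the set of $r\le\rho$ with $r\theta\in(U-z)\setminus G$ has length at least $\min\{\e,|[0,\rho]\setminus G_\theta|\}$.

If this minimum equals $\e$ for at least half of the directions $\theta$ considered, the first alternative holds. Otherwise $|G\cap B_\rho|\ge c\rho^n$, and by \eqref{layer} the set $p+\conv(G\cap B_\rho)$ contains a ball of radius $c\rho$. In this ball $u\ge t-C\rho^{1+\beta}$, by Proposition \ref{almost}(1). By \eqref{ball}, in the concentric ball of half the radius we have $u\ge t-C\rho^{1+\beta}+c\rho^{1+s}\ge t+2\e$. This is the second alternative.

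\smallskip
\noindent{\bf Step 4: a rough estimate along rays.}

For $\rho\le2L$ let $f_\rho(\zeta):=|\zeta|^{1-n}\chi_{B_\rho}(\zeta)$, and define
\[
S_x:=\conv\big((A-x)\cap\overline B_\rho\big),\qquad S_y:=\conv\big((A-y)\cap\overline B_\rho\big),\qquad S:=(1-\lambda)S_x+\lambda S_y .
\]
These convex sets contain $0$, so the integral of $f_\rho$ on each of them is the integral over $\Sp$ of its radial function. The radial function of $S$ is at least the convex combination of the other two. Hence
\[
\int_Sf_\rho\ge(1-\lambda)\int_{A-x}f_\rho+\lambda\int_{A-y}f_\rho .
\]
By \eqref{pair} and Proposition \ref{almost}(1), $u\ge t-C\delta^{1-\beta}\rho$ in $p+\xi+S$ for every $\xi\in B_\e$. If $\rho\ge r_1$, then \eqref{ball} shows that $G$ contains all points of $S$ at distance at least $h:=\delta^{1-2\beta}\rho$ from $\R^n\setminus S$. Applying \eqref{layer} to $S\cap\overline B_r$ for dyadic $r\in[h,\rho]$, we conclude that
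\[
\D(f_\rho)\ge-C|\log d|\,\delta^{1-2\beta}\rho .
\]
For $\rho<r_1$ we use the trivial bound $\D(f_\rho)\ge-C\rho$. The function $|\zeta|^{n-1}K_2(\zeta)$ is radial and nonincreasing, so $K_2$ is a superposition of the $f_\rho$ with nonnegative weights. Integrating in $\rho$ and using \eqref{sizes}, we obtain
\[
\D(K_2)\ge-C|\log d|\,\delta^{1-2\beta}\|K_2\|_{L^1}-C\int_{B_{r_1}}K_1\ge-\delta^{0.99}\mu_0 .
\]
On the other hand $\e\,k(w)\ge\delta^{0.951}\mu_0$. By \eqref{goal}, \eqref{split} and \eqref{far}, the first alternative in \eqref{alt} is impossible for $\rho=w$. Therefore
\begin{equation}\label{fatw}
A\cap B(p,w)\text{ contains a ball of radius }cw .
\end{equation}

\smallskip
\noindent{\bf Step 5: two consequences of \eqref{fatw}.}

We first show that
\begin{equation}\label{lambda}
\min\{\lambda,1-\lambda\}\ge\delta^{0.06}.
\end{equation}
By symmetry we may assume that $\lambda\le1/2$. We move $(x+y)/2$ towards the center of the ball in \eqref{fatw}, by the fraction $Cd^{1+\beta'}/w\le\delta^{0.949}$ of the way. By Proposition \ref{almost}(1) we reach a point $y'\in A$. Then $|x-y'|\le0.6\,d$ and $\dist(z,[x,y'])\le\e+C\lambda d\delta^{0.949}$. Now \eqref{alltriples} gives
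\[
t'-2\e=u(z)\ge t'-\e-\e(0.6\,d)-C\lambda d\delta^{0.949},
\]
and \eqref{lambda} follows, since $\e(0.6\,d)\le0.6\,\e$.

Next we show that there is a vector $b$ with $|b|\le1$ such that
\begin{equation}\label{fatL}
B(p+Lb,c\delta^{0.4}L)\subseteq A\cap B(p,L).
\end{equation}
If $L\le d\delta^{-0.35}$ this follows from \eqref{fatw}. Otherwise $L>10R$, so equality holds in \eqref{defL} at $\rho=L$, and $|A\cap B(p,L)|\ge\delta^{0.4}L^n$. Then \eqref{fatL} follows from \eqref{layer} and Proposition \ref{almost}(1).

\smallskip
\noindent{\bf Step 6: a gain when $A$ is thick.}

We claim that there is a smooth function $\psi$ supported in $B_{4R}$, with $0\le\psi\le1$ and $|\nabla\psi|\le C/R$, such that
\begin{equation}\label{gain}
\int_{(U-z)\setminus G}K_1+k(R)R^{1-n}\D(\psi)\ge c\,\e\,k(R),\qquad\D(\psi)\ge0 .
\end{equation}
If the first alternative in \eqref{alt} holds for $\rho=R$, we take $\psi=0$. Otherwise $A\cap B(p,R)$ contains a ball $B(p+o,c_1R)$. Let $\hat A:=\conv(A\cap\overline B(x,5R))$. By Proposition \ref{almost}(2) there is a unit vector $e$ with $\hat A-p\subseteq\{\zeta\cdot e\le R/10\}$. We use coordinates $(\zeta',\zeta_n)$ centered at $o$, with last axis $e$. In the cylinder
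\[
\{|\zeta'|\le c_1R/2,\ -c_1R/2\le\zeta_n\le2R\}
\]
the set $\hat A-p$ is the subgraph of a concave function with values in $[c_1R/2,1.1R]$. Let $\psi:=\psi_1(\zeta'/R)\psi_2(\zeta_n/R)$. Here $\psi_1,\psi_2$ are fixed smooth functions with values in $[0,1]$, $\psi_1\not\equiv0$ is supported in $\{|\zeta'|\le c_1/4\}$, and $\psi_2$ equals $1$ in $[0,3/2]$ and is supported in $[-c_1/4,7/4]$.

Since $d\ll R$, the function $\xi\mapsto\int_{\hat A-\xi}\psi$ is concave in $\overline B(p,d)$. Indeed, up to an affine function, it is an average of translates of the concave function above. By Proposition \ref{almost}(1) and \eqref{layer} we have $|\hat A\setminus A|\le CR^{n+\beta'}$. So the second derivatives of $\xi\mapsto\int_{(\hat A\setminus A)-\xi}\psi$ are bounded by $CR^{n-2+\beta'}$, and
\[
(1-\lambda)\int_{A-x}\psi+\lambda\int_{A-y}\psi\le\int_{A-p}\psi+Cd^2R^{n-2+\beta'}\le\int_{A-p}\psi+\delta^{0.04}\e R^{n-1}.
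\]
By \eqref{incl}, on each vertical line of the cylinder $G$ contains a segment of length $\e$ above the highest point of $A-p$ in the cylinder, and $\psi_2=1$ there. Hence $\int_G\psi\ge\int_{A-p}\psi+c\e R^{n-1}$. Thus $\D(\psi)\ge c\e R^{n-1}$, which proves \eqref{gain}.

\smallskip
\noindent{\bf Step 7: a superlinear estimate along bent rays.}

Let $\tilde K:=K_2-c_2k(R)R^{1-n}\psi$, with $c_2>0$ small. We prove that
\begin{equation}\label{sharp}
\D(\tilde K)\ge-\delta^{1.09}\mu_0 .
\end{equation}
For a small constant $c_0=c_0(n)$ and $r\in[0,3L]$ we set
\[
\kappa:=\frac{c_0}{5|\log d|},\qquad\varphi(r):=\kappa\,r\log\frac1{r+r_1},\qquad\Gamma_\theta(r):=r\theta+\varphi(r)b\quad(\theta\in\Sp),
\]
with $b$ as in \eqref{fatL}. The function $\varphi$ is concave, and
\begin{equation}\label{phi}
0\le\varphi'\le c_0,\qquad r|\varphi''|\le c_0,\qquad\varphi(r)-r\varphi'(r)=\frac{\kappa r^2}{r+r_1}\ge\frac{\kappa r}2\quad\text{if }r\ge r_1 .
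\end{equation}
The map $r\theta\mapsto\Gamma_\theta(r)$ is bi-Lipschitz, and its image contains $B_{2L}$. In these coordinates $\tilde K\,d\zeta=W_\theta(r)\,dr\,d\theta$, where
\[
W_\theta(r):=\tilde K(\Gamma_\theta(r))\,\big(1+\varphi'(r)\,\theta\cdot b\big)\,r^{n-1}.
\]
If $\tilde K$ is replaced by $K_1$ in this formula, then by \eqref{mu} and \eqref{phi} the logarithmic derivative with respect to $\log r$ is at most $-1+2\gamma+C(n)c_0\le-3/4$. The factor $\chi(|\Gamma_\theta|/L)$ is nonincreasing. On the support of $\psi$ we have $K_2=K_1\ge c\,k(R)R^{1-n}$. So, if $c_2$ is small, $r^{1/2}W_\theta(r)$ is nonnegative and nonincreasing. Equivalently, $F_\theta(r):=\int_0^rW_\theta$ is a nondecreasing concave function of $\sqrt r$.

We fix $\theta$ and drop it from the notation. The following claim allows us to pass from a chord of $\Gamma$ to $\Gamma$ itself.

\smallskip
\emph{Claim. Let $\bar r\in[2r_1,3L]$, $\sigma\in[1/2,1)$ and $\bar\zeta=\bar r\theta+\bar\varphi b$, where $0\le\varphi(\bar r)-\bar\varphi\le16c_0(1-\sigma)\bar r$. Assume that $u\ge t-\eta$ in $B(p+\bar\zeta,\e)$, with $0\le\eta\le c\big((1-\sigma)\kappa\delta^{0.4}\bar r\big)^{1+s}$. Then $\Gamma(\sigma\bar r)\in G$.}
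\smallskip

To prove it, write
\[
\Gamma(\sigma\bar r)=\sigma\bar\zeta+(1-\sigma)\vartheta b,\qquad\vartheta:=\frac{\varphi(\sigma\bar r)-\sigma\bar\varphi}{1-\sigma}.
\]
By concavity $\vartheta\ge\varphi(\sigma\bar r)-\sigma\bar r\varphi'(\sigma\bar r)\ge\kappa\bar r/4$. By monotonicity $\vartheta\le\varphi(\bar r)+16c_0\bar r\le17c_0\bar r\le L$. Fix $\xi\in B(p,\e)$. Since $\e\ll\delta^{0.4}L$, \eqref{fatL} gives $u\ge t$ in $B(\xi+Lb,c\delta^{0.4}L)$. Proposition \ref{almost}(3) with vertex $\xi$ then gives $u\ge t$ in $B(\xi+\vartheta b,c\delta^{0.4}\vartheta)$. We apply the same proposition to this last ball, at level $t-\eta$ and with vertex $\xi+\bar\zeta$. This is allowed because $C\bar r^{\beta'}\ll\kappa\delta^{0.4}$. We find that
\[
u\ge t-\eta\qquad\text{in }B\big(\xi+\Gamma(\sigma\bar r),c(1-\sigma)\kappa\delta^{0.4}\bar r\big).
\]
By \eqref{ball} we get $u(\xi+\Gamma(\sigma\bar r))\ge t$, and the claim is proved.

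Iterating the claim with $\eta=0$ and $\bar\varphi=\varphi(\bar r)$, we see that
\begin{equation}\label{star}
\Gamma(r)\in G\quad\Longrightarrow\quad\Gamma(r')\in G\ \text{ for all }r'\in[2r_1,r].
\end{equation}
Now let $r_x$ and $r_y$ be the largest $r\in[0,3L]$ such that $\Gamma(r)\in A-x$ and $\Gamma(r)\in A-y$, respectively. Set
\[
\bar r:=(1-\lambda)r_x+\lambda r_y,\qquad r_*:=\big((1-\lambda)\sqrt{r_x}+\lambda\sqrt{r_y}\big)^2\le\bar r .
\]
The concavity of $F$ in $\sqrt r$ gives
\begin{equation}\label{conc}
(1-\lambda)F(r_x)+\lambda F(r_y)\le F(r_*).
\end{equation}
Assume that $\bar r\ge2r_1$, and let $X:=|r_x-r_y|/\bar r$. By \eqref{lambda} we have $X\le\delta^{-0.06}$ and
\begin{equation}\label{gap}
\frac{\bar r-r_*}{\bar r}\ge\frac{\lambda(1-\lambda)(r_x-r_y)^2}{4\bar r\max\{r_x,r_y\}}\ge\frac{\delta^{0.06}X^2}{8(1+X)} .
\end{equation}
We define $\sigma$ by
\[
1-\sigma:=\min\Big\{\frac12,\ \frac{\bar r-r_*}{\bar r}+\delta^{1.1}\Big\}.
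\]
Then $1-\sigma\ge\delta^{0.59}X$. For $X\ge1$ this is clear from \eqref{gap}, while for $X\le1$ we use $\delta^{0.59}X\le\delta^{0.06}X^2/16+4\delta^{1.12}$.

We check the assumptions of the claim for $\bar\zeta:=(1-\lambda)\Gamma(r_x)+\lambda\Gamma(r_y)$. Here $\bar\varphi=(1-\lambda)\varphi(r_x)+\lambda\varphi(r_y)$. We use the bound on $\varphi''$ in \eqref{phi} if $|r_x-r_y|\le\frac12\max\{r_x,r_y\}$, and the bound on $\varphi'$ otherwise. Together with \eqref{gap} they give
\[
0\le\varphi(\bar r)-\bar\varphi\le2c_0\frac{\lambda(1-\lambda)(r_x-r_y)^2}{\max\{r_x,r_y\}}\le8c_0(\bar r-r_*)\le16c_0(1-\sigma)\bar r .
\]
By \eqref{pair} we can take $\eta=2\delta^{1-\beta}|r_x-r_y|$. Since $(1-\sigma)\kappa\delta^{0.4}\bar r\ge d^6$, we have
\[
c\big((1-\sigma)\kappa\delta^{0.4}\bar r\big)^{1+s}\ge c\,d^{6s}\kappa\,\delta^{0.99}|r_x-r_y|\ge\eta .
\]
So $\Gamma(\sigma\bar r)\in G$. Moreover $\sigma\bar r\ge\max\{\bar r/2,\ r_*-\delta^{1.1}\bar r\}$. As $W$ is nonincreasing, \eqref{sizes} gives
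\[
F(r_*)-F(\sigma\bar r)\le\delta^{1.1}\bar r\,W(\bar r/2)\le C\delta^{1.1-\gamma}\mu_0 .
\]
Combining this with \eqref{star} and \eqref{conc}, we obtain
\[
\int_0^{3L}\chi_G(\Gamma(r))W(r)\,dr\ge(1-\lambda)F(r_x)+\lambda F(r_y)-F(2r_1)-C\delta^{1.1-\gamma}\mu_0 .
\]
By \eqref{conc} this inequality holds also when $\bar r<2r_1$. We integrate it over $\theta\in\Sp$. Since $\int_{A-x}\tilde K\le\int_{\Sp}F_\theta(r_x)\,d\theta$, and similarly for $y$, the last bound in \eqref{sizes} yields \eqref{sharp}.

\smallskip
\noindent{\bf Step 8: conclusion.}

We have $K_1=\tilde K+c_2k(R)R^{1-n}\psi+K_3$. By \eqref{split}, \eqref{far}, \eqref{gain} and \eqref{sharp},
\[
J\ge c\,\e\,k(R)-2\delta^{1.09}\mu_0\ge\big(c\,\delta^{1.051}-2\delta^{1.09}\big)\mu_0 .
\]
If $d_1$ is small, this contradicts \eqref{goal}.
\end{proof}

\section{Singularities of the flow of pinched sets}\label{final}

We can now prove the convexity estimate. The statements of this section refer to the flow \eqref{flow}, in the original units of length and time.

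\begin{theorem}\label{main}
Let $n\ge2$, $a>0$ and $\beta=10^{-4}$. There are $s_0\in(0,\beta/4)$ and $\rho_1,C>0$, depending only on $n$ and $a$, with the following property. Let $s\le s_0$, let $E\subset\R^n$ be $(a,r)$-pinched, and let $E_t$ be its level set flow.
\begin{enumerate}
\item The implication \eqref{est} holds for all $t\ge0$.
\item Let $t\ge0$, $x\in\R^n$ and $\rho\le\rho_1r$. Then $E_t$ contains the center of every ball of radius $C\rho(\rho/r)^{\beta/2}$ contained in $\conv(E_t\cap B(x,\rho))$.
\item Every time slice of every limit flow is convex.
\end{enumerate}
\end{theorem}

\begin{proof}
We scale to $r=1$, fix a small $\ell>0$, and show that $M\equiv0$. The function $M$ is continuous and nondecreasing. If $M(T)>0$, the supremum is attained, since the triples with $\Phi_T>0$ form a bounded set, and at a maximum point $x\ne y$. Proposition \ref{maxpoint} then gives $0<u(z)<T$. In particular $M(0)=0$.

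At such a maximum point, \eqref{int} and the inclusion $A\subseteq U$ give
\[
H^K_U(z)-(1-\lambda)H^K_A(x)-\lambda H^K_A(y)\le2\sup_{|h|\le2d}\|K(\cdot+h)-K\|_{L^1}\le C_\ell\,d^\gamma ,
\]
where $C_\ell$ does not depend on $T$. By \eqref{speed} we get $d^{2\beta}\le3C_\ell d^\gamma$. Since $\gamma>2\beta$, it follows that $d\ge d_\ell$ for some $d_\ell>0$ independent of $T$.

Assume that $M\not\equiv0$, and let $T_0:=\max\{T\text{ s.t. }M(T)=0\}$. As $T\downarrow T_0$, the maximum points of $\Phi_T$ converge, along a sequence, to an admissible triple with $|x-y|\ge d_\ell$ and $\Phi_{T_0}=0$. This contradicts Proposition \ref{nocontact}. Hence $M\equiv0$ for all small $\ell>0$, and by Proposition \ref{arrival}(3) also for $\ell=0$.

Recalling that the unit of time is $2s/a$, we obtain (1). Item (2) is Proposition \ref{almost}(1), since $\beta'\ge\beta/2$.

Finally, let $(\xi,\tau)$ and $(\xi',\tau)$ belong to a limit flow. They are limits of points $(\xi_j,\tau_j)$ and $(\xi_j',\tau_j')$ of the rescaled flows. By (1), the $j$-th rescaled flow contains the segment $[\xi_j,\xi_j']$ at time
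\[
\min\{\tau_j,\tau_j'\}-\frac{4s}a\Big(\frac{\rho_j}r\Big)^{\beta-s}|\xi_j-\xi_j'|^{1+\beta}.
\]
These times converge to $\tau$ because $\beta>s$. This proves (3).
\end{proof}

By Remark \ref{every} we obtain a statement with no assumption on the curvature.

\begin{corollary}\label{all}
For every $n\ge2$ there is $s_0(n)>0$ with the following property. Let $E$ be the closure of a bounded open set of class $C^{1,1}$, with exterior tangent balls of radius $r\le\diam E$. If $s\le s_0(n)$ and $\diam E\le(4/3)^{1/s}r$, then all the conclusions of Theorem \ref{main} hold, with $a=|\Sp|/4$.
\end{corollary}

We end by showing that blow-ups at points of large curvature do not degenerate.

\begin{theorem}\label{noncoll}
In the setting of Theorem \ref{main}, there are $\theta,c,C>0$, depending only on $n$ and $a$, such that the following holds. Let $\partial E_t$ be of class $C^{1,1}$ near $x\in\partial E_t$, and assume that $H:=H^s_{E_t}(x)\ge Cr^{-s}/s$. Then, for every $\rho\le(c/H)^{1/s}$, both $E_t\cap B(x,\rho)$ and $B(x,\rho)\setminus E_t$ contain a ball of radius $\theta\rho$.
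\end{theorem}

\begin{proof}
We scale to $r=1$. If $C$ is large, the radii $\rho$ under consideration satisfy $\rho\le\rho_1$ and $C_1\rho^{\beta'}\le\theta$. The claim for $B(x,\rho)\setminus E_t$ follows from Proposition \ref{almost}(2).

Suppose that $E_t\cap B(x,\rho)$ contains no ball of radius $\theta\rho$. By Proposition \ref{almost}(1) its convex hull contains no ball of radius $2\theta\rho$, so by \eqref{layer} it has volume at most $C(n)\theta\rho^n$. If $\theta$ is small, the annulus $B(x,\rho)\setminus B(x,\rho/2)$ then contributes at least $c(n)\rho^{-s}$ to $H$. By Proposition \ref{almost}(2), the rest of $\R^n$ contributes at least
\[
-C'\int_0^{\rho_1}\varrho^{\beta'-1-s}\,d\varrho-|\Sp|\int_{\rho_1}^\infty\varrho^{-1-s}\,d\varrho\ge-\frac{C''}s .
\]
Taking $C\ge C''$ we get $2H\ge c(n)\rho^{-s}$, which is false if $c<c(n)/2$.
\end{proof}

\begin{remark}
Theorem \ref{main} excludes the annular self-shrinkers of \cite{CN1} as singularity models of pinched flows. It also excludes all nonflat stationary cones, since a convex cone with zero curvature is a half-space. This holds in every dimension, although for small $s$ singular minimizing cones exist already in $\R^7$ \cite{P}.
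\end{remark}

\begin{remark}
The smallness of $s$ is used in two ways. In Steps 2--7 of Proposition \ref{nocontact}, each use of \eqref{ball} loses a factor $d^{-Cs}$, and these factors must be small compared with powers of $\delta$. In Step 1, the curvature has to dominate the contribution of a bounded range of scales. We expect Theorem \ref{main}(3) to hold for every $s\in(0,1)$ and every strictly mean convex initial set, but the present argument does not give this.
\end{remark}

\end{document}
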